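# Beyond Zink's bound: new lower bounds for Ihara's constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We improve the best known lower bound for Ihara's constant $A(q)$ for every prime power $q$ that is neither a square nor a prime, and for $q=2,3,5,7,11,13$. In particular, the bounds of Zink and of Bassa–Beelen–Garcia–Stichtenoth are never sharp, and the conjecture $A(8)=3/2$ is false. We also show that the Tsfasman–Vlăduţ–Zink bound improves on the Gilbert–Varshamov bound over $\mathbb F_{125}$, the last open case among non-prime fields. Our curves are explicit étale covers of the affine line. We bound their genus by a quantitative form of the Frobenius argument behind the local model theorem for shtukas.

## 1. Introduction

Let $N_q(g)$ be the largest number of rational points on a smooth, projective, geometrically connected curve of genus $g$ over $\mathbb F_q$. Ihara's constant is
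$$A(q)=\limsup_{g\to\infty}N_q(g)/g .$$

### Previous results

Drinfeld and Vlăduţ [DV] proved $A(q)\le\sqrt q-1$. Equality holds when $q$ is a square [Ih, TVZ]. No other value of $A(q)$ is known.

For $q=p^{2m+1}$ with $p$ prime and $m\ge1$, the best known lower bound is
$$A(q)\ \ge\ A_0(q):=2\left(\frac1{p^m-1}+\frac1{p^{m+1}-1}\right)^{-1}.$$
It is due to Zink [Zi] for $m=1$ (1985), and to Bassa, Beelen, Garcia and Stichtenoth [BBGS1] in general. Whether it is sharp has been open. Beelen's survey [Be, §2.1] records that the first case, $A(8)=3/2$, is "sometimes conjectured".

For prime fields, Serre [Se] proved $A(p)\gg\log p$. The best bounds for small primes come from class field towers and appear in the table below. Bassa and Ritzenthaler [BR] constructed recursive towers giving $A(q)\ge 2/(q-2)$ for $q>3$.

### New results

**Theorem 1.** *Let $p$ be a prime and $m\ge0$. Put $a=p^{m+1}$, $b=p^m$ and $q=ab=p^{2m+1}$.*

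1. *If $q=2$, then $A(q)\ge 1/3$.*
2. *If $p$ is odd, then*
$$A(q)\ \ge\ \frac{2(q-1)}{\max\{\,a+3+(a+1)/q,\ \ 4b+2\,\}}.$$
3. *If $p=2$ and $m\ge1$, then*
$$A(q)\ \ge\ \frac{4(q^2-1)}{6b(q+1)+5q+4}.$$

*Each bound comes from an explicit tower of Galois covers of $\mathbb P^1$ that are unramified outside $\infty$ and totally split at $0$.*

| $q$ | previous bound | Theorem 1 | $\sqrt q-1$ |
|---|---|---|---|
| 2 | 0.3169… [DM] | 1/3 = 0.3333… | 0.414… |
| 3 | 0.4928… [DM] | 6/11 = 0.5454… | 0.732… |
| 5 | 8/11 = 0.7272… [Te, AM] | 20/23 = 0.8695… | 1.236… |
| 7 | 12/13 = 0.9230… [HS] | 14/13 = 1.0769… | 1.645… |
| 11 | 8/7 = 1.1428… [HS] | 110/83 = 1.3253… | 2.316… |
| 13 | 4/3 = 1.3333… [LM] | 52/37 = 1.4054… | 2.605… |
| 8 | 3/2 [Zi] | 63/38 = 1.6578… | 1.828… |
| 27 | 16/5 = 3.2 [Zi] | 26/7 = 3.7142… | 4.196… |
| 32 | 21/5 = 4.2 [BBGS1] | 1023/239 = 4.2803… | 4.656… |
| 125 | 48/7 = 6.8571… [Zi] | 15500/1763 = 8.7918… | 10.180… |

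**Corollary 2.** *For every prime $p$ and every $m\ge1$, we have $A(p^{2m+1})>A_0(p^{2m+1})$. If $p\ge5$, then moreover $A(p^{2m+1})>2(p^m-1)$.*

For fixed $p$ and $m\to\infty$ we have $A_0(p^{2m+1})\sim\frac{p}{p+1}\,2p^m$. So for $p\ge5$ the leading term improves.

Algebraic geometry codes attain the Tsfasman–Vlăduţ–Zink line $R=1-\delta-1/A(q)$. By [TVZ, BBGS2], this line rises above the Gilbert–Varshamov curve on some interval for every non-prime $q\ge49$, except possibly $q=125$. We remove the exception.

**Corollary 3.** *Let $q$ be a prime power that is not prime. The Tsfasman–Vlăduţ–Zink line rises above the Gilbert–Varshamov curve on some interval if and only if $q\ge49$.*

We do not determine $A(q)$ for any non-square $q$. Over prime fields our bounds are below $2$, so they do not improve Serre's bound for large $p$.

### The method and its sources

Our curves parametrize the solutions, modulo $t^n$, of a matrix equation $\sigma(Y)=Y\,M(x)$, where $\sigma$ is Frobenius. In other words, they parametrize level structures on a family of shtukas over the $x$-line. If $M(0)=1$, all points above $0$ are rational. The difficulty is to bound the wild ramification at infinity.

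For this we use the key step in Arasteh Rad's proof of the local model theorem for Rapoport–Zink spaces of local shtukas [AR, Theorem 3.1]. It is a form of Drinfeld's rigidity of quasi-isogenies; see also [HV]. The Frobenius of a square-zero thickening factors through the subscheme being thickened. Hence a deformation of the Frobenius structure determines the deformation of a trivialization, by an explicit formula.

In our setting the formula is $H=\sigma(H)B^{-1}$, equation (2) below. We observe that it also propagates bounds on pole orders through all infinitesimal neighbourhoods of the generic point. This gives a genus bound that is uniform in $n$, without computing any ramification group.

Bounding ramification through a disc on which a cover splits is an idea familiar from Fontaine [Fo] and Abbes–Saito [AS]. Boundedness of ramification for Tate modules of Drinfeld modules is studied by Mornev [Mo]. Our matrices $M$ are products of Frobenius-twisted simple root subgroups of affine type $A_1^{(1)}$, $A_2^{(2)}$ and $E_6^{(1)}$. This choice was suggested by the Hermitian, Suzuki and Ree curves, which are related in a similar way to finite root systems.

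## 2. The towers and their genus

In Sections 2–4, $q$ is any power of $p$.

For an $\mathbb F_q$-algebra $R$, let $\sigma$ be the endomorphism of $R[t]/(t^n)$ that fixes $t$ and is the $q$-th power map on $R$. It acts on matrices entrywise. The *coefficients* of a vector or matrix over $R[t]/(t^n)$ are the coefficients of the powers of $t$ in its entries.

Fix $M(x)\in \mathrm{SL}_r(\mathbb F_q[x,t])$ with $M(0)=1$. For $n\ge1$, let $G_n$ be the smooth connected algebraic group over $\mathbb F_q$ with $G_n(R)=\mathrm{SL}_r(R[t]/(t^n))$. Consider the closed subscheme of $\mathbb A^1\times G_n$ defined by
$$\sigma(Y)=Y\,M(x).\tag{1}$$
It is a pullback of the Lang covering $Y\mapsto Y^{-1}\sigma(Y)$, so it is a finite étale $G_n(\mathbb F_q)$-torsor over $\mathbb A^1$ [La].

Let $C_n^\circ$ be its connected component through the rational point $(0,1)$. This is a smooth, geometrically connected curve, and a Galois cover of $\mathbb A^1$. Let $D_n$ be the degree of the cover, and let $C_n$ be the smooth compactification of $C_n^\circ$. Reduction modulo $t^n$ gives maps $C_{n+1}\to C_n$.

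**Lemma 4.** *We have $\#C_n(\mathbb F_q)\ge D_n$. If $M(1)\in\mathrm{SL}_r(\mathbb F_q[t])$ has infinite order, then $D_n\to\infty$.*

*Proof.* At $x=0$, equation (1) reads $\sigma(Y)=Y$. So all $D_n$ geometric points above $0$ are rational.

If $(1,Y)$ is a geometric point of $C_n^\circ$, so are its Frobenius conjugates $(1,YM(1)^j)$. Thus $D_n$ is at least the order of $M(1)$ modulo $t^n$. This order tends to infinity if $M(1)$ has infinite order. ∎

Now fix $n$. Let $\mathcal O$ be the coordinate ring of $C_n^\circ$, let $F$ be its fraction field, and let $Y\in G_n(\mathcal O)$ be the tautological solution of (1). The $\mathbb F_q$-algebra $\mathcal O$ is generated by $x$ and the coefficients of $Y$.

For a place $P$ of $F$ above $x=\infty$, with ramification index $e(P)$, define the normalized pole order
$$\nu(f)=-\operatorname{ord}_P(f)/e(P),\qquad \nu(0)=-\infty .$$
On $\mathbb F_q[x]$ this is the degree. For a vector or matrix $X$ over $F[t]/(t^n)$, let $\nu(X)$ be the maximum of $\nu$ on its coefficients. Then
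$$\nu(X+X')\le\max\{\nu(X),\nu(X')\},\qquad \nu(XX')\le\nu(X)+\nu(X'),\qquad \nu(\sigma X)=q\,\nu(X).$$

Let $s$ be a new variable and let $\varepsilon>0$. Call a matrix polynomial $\sum_jB_js^j$ *$\varepsilon$-bounded at $P$* if $\nu(B_j)\le j\varepsilon$ for all $j$. Products of $\varepsilon$-bounded polynomials are $\varepsilon$-bounded.

**Proposition 5.** *Suppose that*
$$B(s):=Y\,M(x+s)\,M(x)^{-1}\,Y^{-1}$$
*is $\varepsilon$-bounded at every place $P$ above $\infty$. Then $2g(C_n)-2\le\varepsilon D_n$.*

*Proof.* Fix $P$.

*Step 1: the Frobenius recursion.* Since $\mathcal O$ is étale over $\mathbb F_q[x]$, there is a unique $\mathbb F_q$-algebra homomorphism $T:\mathcal O\to F[[s]]$ with $T(x)=x+s$ and $T(f)\equiv f \pmod s$ for all $f$. It satisfies
$$T(f)=f+\frac{df}{dx}\,s+\cdots .$$

Write $T(Y)=HY$, where $H=\sum_jH_js^j$ and $H_0=1$. The map $T$ commutes with $q$-th powers. Applying it to (1) gives $\sigma(H)\,Y M(x)=HY M(x+s)$, where $\sigma(s)=s^q$. That is,
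$$\sigma(H)=HB.\tag{2}$$
Since $B_0=1$, comparing coefficients of $s^j$ for $j\ge1$ gives
$$H_j=\sigma(H_{j/q})-\sum_{i<j}H_iB_{j-i},$$
where the first term is omitted if $q\nmid j$. By induction, $\nu(H_j)\le j\varepsilon$ for all $j$.

*Step 2: a bound for $d/dx$ on all of $F$.* Fix $\eta>\varepsilon$. Let $\mathcal T\subset F[[s]]$ be the ring of series $\sum c_js^j$ with $\nu(c_j)-j\eta\to-\infty$. On $\mathcal T$ put
$$\nu_\eta\Big(\sum c_js^j\Big)=\max_j\,\big(\nu(c_j)-j\eta\big).$$
This is the logarithm of a Gauss norm, so $\nu_\eta(ff')=\nu_\eta(f)+\nu_\eta(f')$.

By Step 1, $T$ sends the generators of $\mathcal O$ into $\mathcal T$, so $T(\mathcal O)\subset\mathcal T$. Hence $\nu'=\nu_\eta\circ T$ extends to a group homomorphism $\nu':F^\times\to\mathbb R$.

Looking at constant terms shows that $\nu'\ge\nu$ on $\mathcal O$. For nonzero $h\in\mathbb F_q[x]$ we have $\nu'(h)=\nu(h)$, because the coefficient of each $s^j$ in $h(x+s)$ has degree at most $\deg h$. Every element of $F$ has the form $f/h$ with $f\in\mathcal O$ and $h\in\mathbb F_q[x]$. Therefore $\nu'\ge\nu$ on $F^\times$. Applying this to inverses gives $\nu'=\nu$.

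The coefficient of $s$ in $T(f)$ now gives
$$\nu\Big(f^{-1}\frac{df}{dx}\Big)\le\eta$$
for all nonzero $f\in\mathcal O$. The logarithmic derivative of a quotient is the difference of the logarithmic derivatives, so the inequality holds for all $f\in F^\times$. Letting $\eta\to\varepsilon$, we obtain
$$\nu(df/dx)\le\nu(f)+\varepsilon\qquad(f\in F^\times).$$

*Step 3: the divisor of $dx$.* Apply this to a uniformizer $\pi$ at $P$:
$$\operatorname{ord}_P(dx)=-\operatorname{ord}_P(d\pi/dx)=e(P)\,\nu(d\pi/dx)\le e(P)\,\varepsilon-1.$$
The differential $dx$ has no zeros or poles on $C_n^\circ$. Hence
$$2g(C_n)-2=\sum_{P\mid\infty}\operatorname{ord}_P(dx)\deg P\le\varepsilon\sum_{P\mid\infty}e(P)\deg P=\varepsilon D_n.\qquad∎$$

## 3. Products of two additive matrices

From now on $M=M_1M_2$, where $M_1,M_2\in\mathrm{SL}_r(\mathbb F_q[x,t])$ are *additive*:
$$M_i(x+s)=M_i(x)M_i(s).$$
In particular $M(0)=1$. Put $Z=YM_1(x)$, so that $\sigma(Y)=ZM_2(x)$.

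**Proposition 6.** *Suppose that $M(1)$ has infinite order. Suppose also that, for every $n$ and every $P$ above $\infty$, both $YM_1(s)Y^{-1}$ and $ZM_2(s)Z^{-1}$ are $\varepsilon$-bounded. Then $A(q)\ge2/\varepsilon$.*

*Proof.* Additivity gives
$$B(s)=\big(YM_1(s)Y^{-1}\big)\big(ZM_2(s)Z^{-1}\big).$$
So $g(C_n)\le1+\varepsilon D_n/2$ by Proposition 5. By Lemma 4, $\#C_n(\mathbb F_q)\ge D_n\to\infty$. The Weil bound then forces $g(C_n)\to\infty$, and the result follows. ∎

The next lemma reduces the required estimates to finitely many linear inequalities. Let $e_1,\dots,e_r$ be the standard basis, and put $\deg_x0=-\infty$.

**Lemma 7.** *Suppose that real numbers $w_1,\dots,w_r$ satisfy, for all $i,j$,*
$$\text{(a)}\quad w_i+\deg_x(M_1)_{ij}\le w_j,\qquad\qquad \text{(b)}\quad w_i+\deg_x(M_2)_{ij}\le q\,w_j .$$
*Then for every $n$, $P$ and $j$ we have $\nu(Ye_j)\le w_j$ and $\nu(Ze_j)\le w_j$. Moreover,*
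$$q\,\nu(Ye_j)\le\max_i\big(w_i+\deg_x(M_2)_{ij}\big).\tag{3}$$

*Proof.* Let $\kappa=\max_j(\nu(Ye_j)-w_j)$. From $Z=YM_1$ and (a) we get $\nu(Ze_j)\le w_j+\kappa$. From $\sigma(Y)=ZM_2$ and (b) we then get
$$q\,\nu(Ye_j)\le\kappa+\max_i\big(w_i+\deg_x(M_2)_{ij}\big)\le\kappa+qw_j .$$
Thus $q\kappa\le\kappa$, so $\kappa\le0$. All the assertions follow. ∎

Below, $E_{ij}$ denotes a matrix unit. We use two elementary facts:

- $XE_{ij}X^{-1}$ is the product of column $i$ of $X$ and row $j$ of $X^{-1}$.
- A matrix of finite order over $\mathbb F_q[t]$ has constant trace, because its eigenvalues are roots of unity.

## 4. Rank two: proof of Theorem 1(1)

Let $d$ be a power of $p$, and take
$$M_1=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad M_2=\begin{pmatrix}1&0\\tx^d&1\end{pmatrix}.$$
The trace of $M(1)$ is $2+t$, so $M(1)$ has infinite order.

Put $c=(d+1)/(q-1)$. The weights $(w_1,w_2)=(c,c+1)$ satisfy Lemma 7, because they are positive and $c+1+d=qc$.

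For $X\in\mathrm{SL}_2$, row 2 of $X^{-1}$ has the same entries as column 1 of $X$, up to sign and order. The same holds for row 1 of $X^{-1}$ and column 2 of $X$. Hence
$$\nu(YE_{12}Y^{-1})\le2c,\qquad \nu(ZE_{21}Z^{-1})\le2c+2 .$$
So Proposition 6 applies with
$$\varepsilon=\max\{2c,\ (2c+2)/d\}.$$
For $d=1$ this gives $A(q)\ge(q-1)/(q+1)$. In particular $A(2)\ge1/3$. ∎

*Remarks.* For $q=2$ and $d=1$, equation (1) says that each row $(\sum u_it^i,\sum v_it^i)$ of $Y$ satisfies
$$u_0^2=u_0,\qquad v_i^2+v_i=x\,u_i,\qquad u_{i+1}^2+u_{i+1}=x\,v_i^2 .$$

For $q=d^2$ we get $\varepsilon=2/(d-1)$, which recovers Ihara's inequality $A(q)\ge\sqrt q-1$. By the Drinfeld–Vlăduţ bound, our genus estimate is asymptotically exact in that case.

## 5. Rank three: proof of Theorem 1(2)

Let $p$ be odd, $a=p^{m+1}$, $b=p^m$ and $q=ab$. Put $N=E_{12}+E_{23}$ and take
$$M_1=1+xN+\tfrac12x^2N^2=\begin{pmatrix}1&x&x^2/2\\0&1&x\\0&0&1\end{pmatrix},\qquad M_2=1+tx^aE_{31}.$$
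Both are additive. The trace of $M(1)$ is $3+t/2$, so $M(1)$ has infinite order.

Put $c=(a+2)/(q-1)$. The weights $(c,\,c+1,\,c+2)$ satisfy Lemma 7. Indeed, (a) is an equality on all nonzero entries, and (b) holds because the weights are positive and $c+2+a=qc$. Since $M_2e_2=e_2$, the lemma and (3) give
$$\nu(Ye_1)\le c,\qquad \nu(Ye_2)\le\frac{c+1}{q},\qquad \nu(Ze_3)\le c+2.\tag{4}$$

To bound the inverses, let $J$ be the antidiagonal permutation matrix and put $X^*=J(X^{-1})^{\mathsf T}J$. This is a group automorphism commuting with $\sigma$. We have
$$M_1^*=M_1(-x),\qquad M_2^*=1-tx^aE_{31},\qquad Z^*=Y^*M_1^*,\qquad \sigma(Y^*)=Z^*M_2^* .$$
The proof of Lemma 7 uses only the last two relations and the degrees of the entries. So (4) also holds for $Y^*$ and $Z^*$.

Column $j$ of $X^*$ is row $4-j$ of $X^{-1}$ in reverse order. Therefore
$$\nu(\text{row 3 of }Y^{-1})\le c,\qquad \nu(\text{row 2 of }Y^{-1})\le\frac{c+1}q,\qquad \nu(\text{row 1 of }Z^{-1})\le c+2 .$$
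Combining these with (4) yields
$$\nu(YNY^{-1})\le c+\frac{c+1}q,\qquad \nu(ZE_{31}Z^{-1})\le2c+4 .$$

Now
$$YM_1(s)Y^{-1}=1+s\,YNY^{-1}+\tfrac12s^2(YNY^{-1})^2,\qquad ZM_2(s)Z^{-1}=1+ts^aZE_{31}Z^{-1}.$$
Both are $\varepsilon$-bounded for
$$\varepsilon=\max\Big\{c+\frac{c+1}q,\ \frac{2c+4}a\Big\}=\frac{\max\{a+3+(a+1)/q,\ 4b+2\}}{q-1}.$$
Proposition 6 finishes the proof. ∎

## 6. Type $E_6$: proof of Theorem 1(3)

In this section $b=2^m\ge2$ and $q=2b^2$.

### 6.1. The matrices

Let $\Phi$ be the root system $E_6$, normalized so that $(\rho,\rho)=2$ for all roots $\rho$. Its extended Dynkin diagram has a central node $\beta$ and three arms $\alpha_h,\gamma_h$, for $h=1,2,3$. These seven roots satisfy
$$(\beta,\alpha_h)=(\alpha_h,\gamma_h)=-1,$$
and all other pairs of distinct nodes are orthogonal. They generate the root lattice, subject to the single relation
$$3\beta+2\sum_h\alpha_h+\sum_h\gamma_h=0.\tag{5}$$

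We recall standard facts about the Chevalley Lie algebra $\mathfrak g$ of type $E_6$ over $\mathbb Z$; see [Ca, Chapter 4].

- It has a basis consisting of root vectors $e_\rho$, for $\rho\in\Phi$, and six vectors of weight zero.
- We have $[e_\rho,e_{\rho'}]=\pm e_{\rho+\rho'}$ if $(\rho,\rho')=-1$, and $[e_\rho,e_{\rho'}]=0$ if $(\rho,\rho')\ge0$.
- There is an integral invariant symmetric form $\langle\,,\rangle$ such that $\langle e_\rho,\xi\rangle$ is the coefficient of $e_{-\rho}$ in $\xi$.
- The unipotent operators $U_\rho(y)=\exp(y\operatorname{ad}e_\rho)$ are given by
$$U_\rho(y)\,\xi=\xi+y[e_\rho,\xi]-y^2\langle e_\rho,\xi\rangle e_\rho.\tag{6}$$
They are additive in $y$ and preserve the bracket and the form. Those attached to orthogonal roots commute.

We reduce modulo $2$ and regard these operators as matrices of size $r=78$. Take
$$M_1=\prod_hU_{\alpha_h}(x),\qquad M_2=\Big(\prod_hU_{\gamma_h}(x^b)\Big)\,U_\beta(tx^{2b}).$$
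Both are additive.

The matrix $Y$ preserves the bracket and the form. To see this, let $\omega$ be either tensor. Since $M$ fixes $\omega$, equation (1) shows that the tensor $Y\cdot\omega$ is fixed by $\sigma$. Its coefficients lie in the domain $\mathcal O$, so they lie in $\mathbb F_q$. Evaluating at the point $(0,1)$ gives $Y\cdot\omega=\omega$. The same then holds for $Z=YM_1$.

Consequently, for $X\in\{Y,Z\}$, the operator $XU_\rho(y)X^{-1}$ is given by (6) with $e_\rho$ replaced by $Xe_\rho$. So the boundedness hypothesis of Proposition 6 holds provided that, for all $h$,
$$\nu(Ye_{\alpha_h})\le\varepsilon,\qquad \nu(Ze_{\gamma_h})\le b\,\varepsilon,\qquad \nu(Ze_\beta)\le2b\,\varepsilon.\tag{7}$$

### 6.2. The matrix $M(1)$ has infinite order

Put $V=\prod_hU_{\alpha_h}(1)\prod_hU_{\gamma_h}(1)$, and write $U_\beta(t)=1+tK_1+t^2K_2$. Then $M(1)=VU_\beta(t)$ is conjugate to $W=U_\beta(t)V$.

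For $I\subset\{1,2,3\}$ put $\alpha_I=\sum_{h\in I}\alpha_h$. We have
$$Ve_\beta=\sum_I\pm e_{\beta+\alpha_I},\qquad (\beta,\beta+\alpha_I)=2-|I| .$$
Hence $K_2Ve_\beta=0$ and $K_1Ve_\beta=\pm e_\rho$, where $\rho=2\beta+\sum_h\alpha_h$.

The image of $K_2$ is spanned by $e_\beta$, so $K_2VK_2=0$. Thus $W^2$ has degree at most $3$ in $t$, and its coefficient of $t^3$ is
$$L=K_2VK_1V+K_1VK_2V .$$

By (5), $\rho+\sum_h\gamma_h+\sum_h\alpha_h=-\beta$. The six roots $\alpha_h,\gamma_h$ are linearly independent. So exactly one term in the expansion of $Ve_\rho$ has weight $-\beta$, namely the one that adds each $\gamma_h$ once and then each $\alpha_h$ once. Its coefficient is $\pm1$, because for every $h$
$$(\rho,\gamma_h)=-1,\qquad (\rho+\gamma_1+\gamma_2+\gamma_3,\ \alpha_h)=-1 .$$

It follows that $Le_\beta=\pm e_\beta$, so $L$ is not nilpotent. Therefore $W^{2k}$ has degree exactly $3k$ in $t$ for every $k\ge1$, and $M(1)$ has infinite order.

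### 6.3. The weights

Define the *type* of an element of the root lattice by the homomorphism to $\mathbb Z^2$ with
$$\alpha_h\mapsto(1,0),\qquad \beta\mapsto(0,1),\qquad \gamma_h\mapsto(-2,-1).$$
This respects (5). The type of a basis vector of $\mathfrak g$ is the type of its weight.

Rotation of the three arms is an isometry of order $3$. Averaging a root of type $(i,j)$ over this rotation gives $\frac i3\sum_h\alpha_h+j\beta$. Its squared length is $\frac23(i^2-3ij+3j^2)$, and this is at most $2$. So every type that occurs is among the thirteen listed in the table below.

Let $u,v$ be the real numbers determined by
$$q(u-3)=v+5b,\qquad q(v-3)=u+4b.\tag{8}$$
Explicitly,
$$u=\frac{3q(q+1)+b(5q+4)}{q^2-1},\qquad v=\frac{3q(q+1)+b(4q+5)}{q^2-1}.$$
We have $u-v=b/(q+1)$. Then (8) gives $u<(3q+5b)/(q-1)$, which is less than $5$ because $b\ge2$. Thus
$$3<v<u<5,\qquad u<v+1 .$$
Put $z=(v+4b)/q$. By (8), $0<z<v-3$.

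Assign to each basis vector a number $w$ according to its type:

| type | $w$ |
|---|---|
| $(3,2)$ | $(v+3b)/q$ |
| $(i,1)$, $\ 0\le i\le3$ | $u-i$ |
| $(i,0)$, $\ -1\le i\le1$ | $z+1-i$ |
| $(i,-1)$, $\ -3\le i\le0$ | $v-3-i$ |
| $(-3,-2)$ | $(v+2b)/q$ |

Then $w(0,1)=u$, and $w\le v$ on every other type. We check the two conditions of Lemma 7.

*Condition (a).* A nonzero entry of $M_1$ takes a type $(i,j)$ to a type $(i+k,j)$ and has degree $k$. So (a) holds with equality on all nonzero entries.

*Condition (b).* A nonzero entry of $M_2$ takes a type $\mu$ to a type
$$\lambda=\mu+k(-2,-1)+l(0,1),\qquad k,l\ge0,$$
and has $x$-degree $(k+2l)b$. Put $\varphi(i,j)=\frac32i-2j$. Then this degree equals $(\varphi(\mu)-\varphi(\lambda))\,b$, and the first coordinates of $\lambda$ and $\mu$ have the same parity.

On types with odd first coordinate we have $|\varphi|\le\frac52$ and $w\le v$. On types with even first coordinate we have $|\varphi|\le2$ and $w\le u$. So for a column of type $\mu=(i,j)$, the left side of (b) is at most
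$$\Lambda(\mu):=\begin{cases}v+(\varphi(\mu)+\frac52)\,b& \text{if } i\text{ is odd},\\[2pt] u+(\varphi(\mu)+2)\,b& \text{if } i\text{ is even}.\end{cases}$$

The types with the largest $i$ in each row of the table are
$$(3,2),\quad(3,1),\quad(1,0),\quad(0,-1),\quad(-3,-2).$$
Their values of $\Lambda$ are, respectively,
$$v+3b,\quad v+5b,\quad v+4b,\quad u+4b,\quad v+2b .$$
By (8) and the definition of $z$, these equal $q\,w(\mu)$.

For any other type, $w(\mu)$ exceeds one of those five values of $w$ by at least $1$. Since $q\ge3b+1$, we get
$$q\,w(\mu)\ge q+v+2b>u+5b\ge\Lambda(\mu).$$
This proves (b).

Lemma 7 therefore applies. For every basis vector $e$ of type $\mu$ it gives
$$\nu(Ze)\le w(\mu),\qquad q\,\nu(Ye)\le\Lambda(\mu).\tag{9}$$

### 6.4. Verification of (7)

Take $\varepsilon=u/(2b)$.

*The root $\beta$.* By (9), $\nu(Ze_\beta)\le u=2b\varepsilon$.

*The roots $\gamma_h$.* We have
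$$Ze_{\gamma_h}=Ye_{\gamma_h}\pm x\,Ye_{\gamma_h+\alpha_h}.$$
The two types are $(-2,-1)$ and $(-1,-1)$, with $\Lambda=u+b$ and $\Lambda=v+3b$ respectively. By (9),
$$\nu(Ze_{\gamma_h})\le1+\frac{v+3b}q .$$
By (8), $b\varepsilon=\frac32+\frac{v+5b}{2q}$. So it suffices that $v+b\le q$. This holds because $v<5$ and $5+b\le 2b^2$.

*The roots $\alpha_h$.* We have
$$M_2e_{\alpha_h}=e_{\alpha_h}\pm x^be_{\alpha_h+\gamma_h}\pm tx^{2b}e_{\alpha_h+\beta}\pm tx^{3b}e_{\alpha_h+\beta+\gamma_h}.$$
The four types are $(1,0)$, $(-1,-1)$, $(1,1)$ and $(-1,0)$. From $\sigma(Y)=ZM_2$ and (9),
$$q\,\nu(Ye_{\alpha_h})\le\max\{z,\ v-2+b,\ u-1+2b,\ z+2+3b\}=z+2+3b .$$
The last equality uses $v<u<5$ and $b\ge2$.

By (8), $q\varepsilon=bu=3b+\frac52+\frac v{2b}$. So it suffices that $z\le\frac12+\frac v{2b}$, which is equivalent to
$$b(4-b)\le(b-1)v .$$
This is clear for $b\ge4$. For $b=2$ it holds because $v=290/63>4$.

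This proves (7). Proposition 6 now gives
$$A(q)\ge\frac{4b}u=\frac{4(q^2-1)}{6b(q+1)+5q+4}.\qquad∎$$

## 7. Proofs of the corollaries

*Proof of Corollary 2.* Let $m\ge1$, and suppose first that $p$ is odd. Then
$$\frac{2(q-1)}{A_0(q)}=a+b+\frac{a-1}{b-1}+\frac{b-1}{a-1}>a+b+p .$$
We have $a+b+p\ge4b+3$, $a+b+p\ge a+6$ and $(a+1)/q<1$. So $a+b+p$ exceeds the maximum in Theorem 1(2), and $A(q)>A_0(q)$.

If $p\ge5$, that maximum is less than $a+4$. Also
$$(a+4)(b-1)=q+4b-a-4<q-1 .$$
Hence $A(q)>2(b-1)$.

Now let $p=2$. The number $\varepsilon$ of Section 6.4 equals $(6b^3+5b^2+3b+2)/(4b^4-1)$, and
$$\frac2{A_0(q)}-\varepsilon=\frac{3b^3}{(b-1)(2b-1)(4b^4-1)}>0 .$$
Thus $A(q)\ge2/\varepsilon>A_0(q)$. ∎

*Proof of Corollary 3.* The Gilbert–Varshamov curve is $R=1-h_q(\delta)$, where $h_q$ is the $q$-ary entropy function. The maximum of $h_q(\delta)-\delta$ is $\log_q(2-1/q)$, attained at $\delta=(q-1)/(2q-1)$. So the line rises above the curve exactly when
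$$1/A(q)<\log_q(2-1/q).$$

For $q=125$ this holds, because $A(125)>8$ by Theorem 1 and $(249/125)^8>125$. For the other non-prime $q\ge49$ it holds by [TVZ, BBGS2].

For $q\in\{4,8,9,16,25,27,32\}$ we have $A(q)\le\sqrt q-1\le\log_2q$. Then $1/A(q)\ge\log_q2$, so the inequality fails. ∎

## References

[AM] B. Anglès, C. Maire, *A note on tamely ramified towers of global function fields*, Finite Fields Appl. 8 (2002).

[AR] E. Arasteh Rad, *Local models for Rapoport–Zink spaces for local $\mathbb P$-shtukas*, arXiv preprint (2020).

[AS] A. Abbes, T. Saito, *Ramification of local fields with imperfect residue fields*, Amer. J. Math. 124 (2002).

[BBGS1] A. Bassa, P. Beelen, A. Garcia, H. Stichtenoth, *Towers of function fields over non-prime finite fields*, Mosc. Math. J. 15 (2015); arXiv:1202.5922.

[BBGS2] A. Bassa, P. Beelen, A. Garcia, H. Stichtenoth, *An improvement of the Gilbert–Varshamov bound over nonprime fields*, IEEE Trans. Inform. Theory 60 (2014).

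[Be] P. Beelen, *A survey on recursive towers and Ihara's constant*, arXiv:2203.03310.

[BR] A. Bassa, C. Ritzenthaler, *Good recursive towers over prime fields exist*, Math. Ann. 378 (2020); arXiv:1807.05714.

[Ca] R. W. Carter, *Simple Groups of Lie Type*, Wiley, 1972.

[DM] I. Duursma, K.-H. Mak, *On lower bounds for the Ihara constants $A(2)$ and $A(3)$*, Compos. Math. 149 (2013); arXiv:1102.4127.

[DV] V. G. Drinfeld, S. G. Vlăduţ, *Number of points of an algebraic curve*, Funct. Anal. Appl. 17 (1983).

[Fo] J.-M. Fontaine, *Il n'y a pas de variété abélienne sur $\mathbb Z$*, Invent. Math. 81 (1985).

[HS] L. Hall-Seelig, *New lower bounds for the Ihara function for small primes*, J. Number Theory 133 (2013).

[HV] U. Hartl, E. Viehmann, *The Newton stratification on deformations of local $G$-shtukas*, J. Reine Angew. Math. 656 (2011).

[Ih] Y. Ihara, *Some remarks on the number of rational points of algebraic curves over finite fields*, J. Fac. Sci. Univ. Tokyo 28 (1981).

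[La] S. Lang, *Algebraic groups over finite fields*, Amer. J. Math. 78 (1956).

[LM] W.-C. W. Li, H. Maharaj, *Coverings of curves with asymptotically many rational points*, J. Number Theory 96 (2002); arXiv:math/9908152.

[Mo] M. Mornev, *Local monodromy of Drinfeld modules*, Compos. Math. 160 (2024).

[Se] J.-P. Serre, *Rational Points on Curves over Finite Fields*, Soc. Math. France, 2020.

[Te] A. Temkine, *Hilbert class field towers of function fields over finite fields and lower bounds for $A(q)$*, J. Number Theory 87 (2001).

[TVZ] M. A. Tsfasman, S. G. Vlăduţ, Th. Zink, *Modular curves, Shimura curves, and Goppa codes, better than Varshamov–Gilbert bound*, Math. Nachr. 109 (1982).

[Zi] Th. Zink, *Degeneration of Shimura surfaces and a problem in coding theory*, in Fundamentals of Computation Theory, Lecture Notes in Comput. Sci. 199, Springer, 1985.
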